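\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\T}{\mathcal{T}}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\title{The optimal Erd\H{o}s--Hajnal exponent for $P_5$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Erd\H{o}s--Hajnal conjecture predicts that forbidding any fixed induced subgraph forces a clique or an independent set of polynomial size. For the five-vertex path $P_5$ this is a theorem of Nguyen, Scott and Seymour, but the correct exponent has remained unknown. We show that it equals $1/3$: every $P_5$-free graph on $n$ vertices has a clique or an independent set of size at least $n^{1/3}$, which is best possible up to a factor of $O((\log n)^{1/3})$. In fact, we prove that every $P_5$-free graph with clique number $\omega$ has chromatic number at most $\binom{\omega+1}{2}$. This confirms a conjecture of Choudum, Karthick and Shalu.
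\end{abstract}

\section{Introduction}

We write $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the independence number, the clique number and the chromatic number of a graph $G$, and we set $\hom(G)=\max\{\alpha(G),\omega(G)\}$. A graph is \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. In a random graph $\hom(G)$ is logarithmic in the number of vertices. Erd\H{o}s and Hajnal \cite{EH77,EH89} proposed that $H$-free graphs behave very differently.

\begin{conj}\label{conj:EH}
For every graph $H$ there is some $\varepsilon>0$ such that $\hom(G)\ge |V(G)|^{\varepsilon}$ whenever $G$ is $H$-free.
\end{conj}

The path $P_5$ was the last graph on five vertices for which the conjecture was settled. For over thirty years the best bound in this case was the general estimate $2^{\Omega(\sqrt{\log n})}$ from \cite{EH89}, until Blanco and Buci\'c \cite{BB} raised it to $2^{\Omega((\log n)^{2/3})}$. Nguyen, Scott and Seymour then obtained $2^{(\log n)^{1-o(1)}}$ for every path \cite{NSS5} and a polynomial bound for $P_5$ \cite{NSS7}. Very recently Conjecture~\ref{conj:EH} was proved for all paths by Nguyen \cite{NguyenPaths} and by Huang, Zhou and Zhou \cite{HZZ}; see \cite{NguyenPaths} for an account of further concurrent work.

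These results show that a positive exponent exists for $P_5$, and leave open what it is. Our main result determines it.

\begin{thm}\label{thm:main}
Every $P_5$-free graph $G$ on $n$ vertices has $\hom(G)\ge n^{1/3}$. On the other hand, for every $n\ge2$ some $P_5$-free graph $G$ on $n$ vertices has $\hom(G)=O((n\log n)^{1/3})$.
\end{thm}

The second assertion is a routine consequence of Kim's bound on the Ramsey numbers $R(3,t)$ \cite{Kim}. We derive the first from a statement about colourings, which is of interest in its own right.

\begin{thm}\label{thm:chi}
Every $P_5$-free graph $G$ satisfies $\chi(G)\le\binom{\omega(G)+1}{2}$.
\end{thm}

The problem of bounding $\chi$ in terms of $\omega$ for $P_5$-free graphs goes back to Gy\'arf\'as \cite{Gyarfas}, who gave an exponential bound. Choudum, Karthick and Shalu \cite{CKS} conjectured that $O(\omega^2)$ colours suffice. Scott, Seymour and Spirkl \cite{SSS} reached $\omega^{\log\omega}$ for $\omega\ge 3$, and Nguyen \cite{NguyenChi}, building on \cite{NSS7}, reached $\omega^d$ for a large absolute constant $d$. When $C_5$ is forbidden as well, the exponent was brought down from $40$ \cite{NguyenChi} to $24$ by Lan and Zhong \cite{LZ}, and then to $2$ by Chen, Wu and Xu \cite{CWX}. Theorem~\ref{thm:chi} proves the conjecture of \cite{CKS} in full, and Kim's theorem shows that it is tight up to a factor of $O(\log\omega)$. The bound $\binom{\omega+1}{2}$ is exactly the one which Wagon \cite{Wagon} proved in 1980 for the much smaller class of $2K_2$-free graphs.

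Our proof is short and does not rely on the earlier bounds for $P_5$. Its only tools are Hall's theorem and Gallai's modular decomposition. Several of its ingredients have precedents. Indexing the colours by the vertices and pairs of a maximum clique is Wagon's idea. Vertex weights were used to handle modules by Chudnovsky and Safra \cite{CS} and by Chudnovsky, Penev, Scott and Trotignon \cite{CPST}. The closest earlier work is that of Chen, Wu and Xu \cite{CWX}. They too prove a weighted statement with quadratic demands, contracting modules in the non-neighbourhood of a vertex, reserving colours for them by means of a clique, and applying induction with reduced weights. Their argument is built around one non-neighbourhood and uses the absence of $C_5$. We work with the non-neighbourhoods of all vertices of a heaviest clique at once, and show that their decompositions fit together well enough for a module to collect colours from all of them.

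\medskip
\noindent\textbf{Notation.} Graphs are finite and simple, logarithms have base two, and $\mathbb{N}$ includes $0$. We identify a component with its vertex set. Two disjoint vertex sets form a \emph{pure pair} if either all or none of the possible edges between them are present. For a vertex $q$ of $G$ we let $M(q)$ be the set of vertices not adjacent to $q$, so that $q\in M(q)$. Given a weight function $w$ and a vertex set $C$, we write $w(C)=\sum_{v\in C}w(v)$.

\section{Finding common modules in non-neighbourhoods}\label{sec:modules}

The purpose of this section is to compare the modular decompositions of $G[M(q)]$ and $G[M(q')]$ when $qq'$ is an edge of a $P_5$-free graph $G$. We first recall the relevant notions.

A \emph{module} of a graph $F$ is a non-empty set $X\subseteq V(F)$ such that every vertex outside $X$ is adjacent to all or to none of $X$. Any two disjoint modules form a pure pair, and we call them \emph{adjacent} if the edges between them are present. Two sets \emph{overlap} if they intersect and neither contains the other. A module is \emph{strong} if it overlaps no module. Ordered by inclusion, the strong modules of $F$ form a rooted tree $\T(F)$, with root $V(F)$ and with the singletons as leaves. The children of the root are described by a classical theorem of Gallai \cite{Gallai}; see also the survey \cite{HP}.

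\begin{thm}[Gallai]\label{thm:gallai}
Let $F$ be a graph with at least two vertices. The children of $V(F)$ in $\T(F)$ partition $V(F)$. If $F$ is disconnected, they are the components of $F$. If $\overline F$ is disconnected, they are the components of $\overline F$. If $F$ and $\overline F$ are both connected, then every module other than $V(F)$ lies inside one of them.
\end{thm}

We also need two standard facts about passing between a graph and one of its modules. We give the short proof.

\begin{lem}\label{lem:transfer}
Let $Z$ be a module of a graph $F$.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item A proper subset of $Z$ is a strong module of $F$ if and only if it is a strong module of $F[Z]$.
\item If $F[Z]$ and its complement are both connected, then $Z$ is a strong module of $F$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a module $Y$ of $F$ overlaps $Z$, and fix $y\in Y\setminus Z$. For $u\in Z\cap Y$ and $v\in Z\setminus Y$, the pair $uv$ is an edge exactly when $yv$ is, since $Y$ is a module. Whether $yv$ is an edge does not depend on $v$, since $Z$ is a module. Hence $(Z\cap Y,Z\setminus Y)$ is a pure pair. This proves (b).

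For (a), note that a subset of $Z$ is a module of $F$ if and only if it is a module of $F[Z]$. This gives the ``only if'' direction. Conversely, let $X\subsetneq Z$ be a strong module of $F[Z]$, and suppose that a module $Y$ of $F$ overlaps $X$. Then $Y\not\subseteq Z$, so $Y$ overlaps $Z$. By the first paragraph, $Z\cap Y$ and $Z\setminus Y$ are modules of $F[Z]$. Each of them meets $X$ and neither contains $X$, so both lie inside $X$. This contradicts $X\ne Z$.
\end{proof}

By part (a), the children of a strong module $X$ in $\T(F)$ are the children of the root in $\T(F[X])$. In particular, they depend only on $F[X]$. We say that $X$ is a \emph{join} if the complement of $F[X]$ is disconnected. In this case its children are pairwise adjacent.

The following well-known observation (see for instance \cite[Lemmas 3.4 and 3.5]{CWX}) is the only property of $P_5$-free graphs that we use.

\begin{lem}\label{lem:P5}
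Let $q,q'$ be equal or adjacent vertices of a $P_5$-free graph $G$. Then every component $K$ of $G[M(q)\cap M(q')]$ is a module of both $G[M(q)]$ and $G[M(q')]$.
\end{lem}
\begin{proof}
This is clear if $q=q'$, so assume that $qq'$ is an edge. Then $q,q'\notin K$. By symmetry it suffices to consider $G[M(q)]$. Suppose that some $z\in M(q)\setminus K$ has both a neighbour and a non-neighbour in $K$. Then $z\neq q$, and $z$ is adjacent to $q'$, as otherwise it would belong to $K$. Since $G[K]$ is connected, it has an edge $uv$ such that $z$ is adjacent to $u$ but not to $v$. Now $qq'zuv$ is an induced $P_5$, a contradiction.
\end{proof}

We can now prove the main lemma of the section. Roughly speaking, it says that the two decompositions separate the ends of a common edge in the same way.

\begin{lem}\label{lem:common}
Let $q,q'$ be equal or adjacent vertices of a $P_5$-free graph $G$, and let $uv$ be an edge of $G[M(q)\cap M(q')]$. Let $X$ be the smallest strong module of $G[M(q)]$ containing $u$ and $v$, and let $Y\ni u$ and $Y'\ni v$ be children of $X$. If $X$ is not a strong module of $G[M(q')]$, then $X$ is a join, and both $Y$ and $Y'$ are strong modules of $G[M(q')]$.
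\end{lem}
\begin{proof}
Let $K$ be the component of $G[M(q)\cap M(q')]$ containing $u$ and $v$. By Lemma~\ref{lem:P5} and two applications of Lemma~\ref{lem:transfer}(a),
\begin{equation}\label{eq:transfer}
\text{every strong module of $G[M(q)]$ properly contained in $K$ is a strong module of $G[M(q')]$.}
\end{equation}
The module $K$ meets each of $X,Y,Y'$ and overlaps none of them. By the minimality of $X$ we have $v\in K\setminus Y$ and $u\in K\setminus Y'$. So $Y,Y'\subsetneq K$, and \eqref{eq:transfer} applies to both.

By assumption \eqref{eq:transfer} does not apply to $X$, so $K\subseteq X$. There is an edge between two children of $X$, so $G[X]$ is connected by Theorem~\ref{thm:gallai}. Suppose that its complement is connected too. As $K$ is a module of $G[X]$ which lies inside no child, Theorem~\ref{thm:gallai} gives $K=X$. But then $X$ is a module of $G[M(q')]$, and it is strong by Lemma~\ref{lem:transfer}(b), a contradiction. Hence $X$ is a join.
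\end{proof}

\section{Finding a colouring of a $P_5$-free graph}\label{sec:colouring}

Here we prove Theorem~\ref{thm:chi} and deduce Theorem~\ref{thm:main}. Throughout the section we write
\[
f(k)=\binom{k+1}{2}=\frac{k(k+1)}{2},
\]
which is the number of subsets of size one or two of a $k$-element set.

\subsection{Preliminaries}

We will use the following form of Hall's theorem twice.

\begin{lem}\label{lem:hall}
Let $D_1,\dots,D_m$ be finite sets, and let $e,e_1,\dots,e_m\in\mathbb{N}$ satisfy
\[
\sum_{i\in I}e_i\le e+\Big|\bigcup_{i\in I}D_i\Big|\qquad\text{for every }I\subseteq\{1,\dots,m\}.
\]
Then there are pairwise disjoint sets $L_i\subseteq D_i$ with $|L_i|\le e_i$ for all $i$ and $\sum_{i=1}^m(e_i-|L_i|)\le e$.
\end{lem}
\begin{proof}
Form a bipartite graph with $e_i$ copies of each index $i$ on the left, and with the elements of $\bigcup_i D_i$ together with $e$ dummy elements on the right. Join each copy of $i$ to all of $D_i$ and to all the dummies. The hypothesis gives Hall's condition, so some matching covers the left side. Let $L_i$ consist of the elements of $D_i$ matched to copies of $i$. Then $\sum_i(e_i-|L_i|)$ is the number of dummies used.
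\end{proof}

The next inequality is the reason why a quadratic number of colours is enough.

\begin{lem}\label{lem:numeric}
For all $r,t,p\in\mathbb{N}$ with $r\ge1$ we have
\[
\frac{rt}{2}+f(p)\ge\frac{r}{r+t}\,f(t+p).
\]
\end{lem}
\begin{proof}
Expanding shows that
\[
(r+t)\big(rt+p(p+1)\big)-r(t+p)(t+p+1)=t(r-p)(r-p-1).
\]
The right-hand side is non-negative, because so is any product of two consecutive integers. Now divide by $2(r+t)$.
\end{proof}

\subsection{Proof of the main result}

For the induction we need a weighted version of Theorem~\ref{thm:chi}. One may think of a vertex of weight $m$ as standing for a graph with clique number $m$, which will itself need $f(m)$ colours.

\begin{thm}\label{thm:weighted}
Let $G$ be a $P_5$-free graph, let $w:V(G)\to\mathbb{N}$, and let $k\in\mathbb{N}$ be such that $w(C)\le k$ for every clique $C$. Given any set of $f(k)$ colours, we can assign at least $f(w(v))$ of them to each vertex $v$ so that adjacent vertices receive disjoint sets.
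\end{thm}

\begin{proof}
We use induction on $|V(G)|$, the case of no vertices being trivial. If some vertex $v$ has weight zero or is isolated, we apply induction to $G-v$, and give $v$ no colours in the first case and all colours in the second. So we may assume that all weights are positive and that no vertex is isolated. Since $f$ is increasing, we may also assume that some clique $Q$ has $w(Q)=k$.

Take a set $A$ of $k$ \emph{labels}, and attach each $a\in A$ to a vertex $q_a\in Q$ so that every $q\in Q$ gets exactly $w(q)$ labels. Put $M_a=M(q_a)$ and $\T_a=\T(G[M_a])$. Note that $M_a\ne V(G)$, as $q_a$ is not isolated. For any $a,b\in A$ the vertices $q_a,q_b$ are equal or adjacent, so Lemma~\ref{lem:common} applies to them. Our \emph{colours} will be the $f(k)$ sets $\{a,b\}\subseteq A$, where $a=b$ is allowed.

For $C\subseteq V(G)$ let $S(C)=\{a\in A: M_a\cap C\ne\emptyset\}$. The maximality of $Q$ enters through the following inequality.

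\begin{claim}\label{cl:clique}
Every clique $C$ satisfies $w(C)\le|S(C)|$.
\end{claim}
\begin{proof}
Let $Q'$ be the set of vertices of $Q$ adjacent to every vertex of $C$. Then $Q'$ is disjoint from $C$ and $Q'\cup C$ is a clique. Hence $w(C)\le k-w(Q')=w(Q\setminus Q')=|S(C)|$.
\end{proof}

We now superimpose the trees $\T_a$. Call $X\subseteq V(G)$ a \emph{node} if it belongs to at least one of them, and let
\[
R(X)=\{a\in A: X\text{ is a strong module of }G[M_a]\}.
\]
The children of a node $X$ depend only on $G[X]$, so they are the same in all trees containing $X$. Consequently,
\begin{equation}\label{eq:monotone}
R(X)\subseteq R(Y)\quad\text{whenever $Y$ is a child of $X$.}
\end{equation}
In this situation we call $X$ a \emph{parent} of $Y$. A node may have several parents, coming from different trees. We call a node a \emph{root} if it equals $M_a$ for some $a$. If $Y$ is not a root and $a\in R(Y)$, then exactly one parent $X$ of $Y$ has $a\in R(X)$, namely its parent in $\T_a$. Therefore,
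\begin{equation}\label{eq:partition}
\text{if $Y$ is not a root, then the sets $R(X)$, over the parents $X$ of $Y$, partition $R(Y)$.}
\end{equation}

Define the \emph{excess} of a node $X$ by
\[
e(X)=\max_C\big(w(C)-|S(C)\setminus R(X)|\big),
\]
where $C$ ranges over all cliques contained in $X$, including the empty one. Claim~\ref{cl:clique} gives
\begin{equation}\label{eq:excess}
0\le e(X)\le|R(X)|.
\end{equation}
It also gives $S(\{v\})\neq\emptyset$ for every vertex $v$. So every singleton is a node, with $R(\{v\})=S(\{v\})$ and $e(\{v\})=w(v)$.

Let us describe the plan. We will give every node $Y$ at least $f(e(Y))$ colours, all of them subsets of $R(Y)$. At the singletons this is the number we want. Some of these colours are handed down by the parents of $Y$, and here we use induction. The others are pairs of labels from two different parts of the partition \eqref{eq:partition}, which no parent of $Y$ can use. The next claim decides how the demand of $Y$ is split between the two sources.

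\begin{claim}\label{cl:reserve}
Let $X$ be a node with $|X|\ge2$. For each child $Y$ of $X$ we can choose $L(X,Y)\subseteq R(Y)\setminus R(X)$ and $p(X,Y)\in\mathbb{N}$ so that
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $|L(X,Y)|+p(X,Y)=e(Y)$;
\item $L(X,Y)\cap L(X,Y')=\emptyset$ whenever $Y,Y'$ are adjacent children;
\item $\sum_{Y\in I}p(X,Y)\le e(X)$ for every set $I$ of pairwise adjacent children.
\end{enumerate}
\end{claim}
\begin{proof}
Write $D_Y=R(Y)\setminus R(X)$, and let $I$ be a set of pairwise adjacent children. For each $Y\in I$ choose a clique $C_Y\subseteq Y$ attaining $e(Y)$. The union $C$ of these cliques is a clique contained in $X$, and
\[
S(C)\setminus R(X)\subseteq\bigcup_{Y\in I}\big(S(C_Y)\setminus R(Y)\big)\ \cup\ \bigcup_{Y\in I}D_Y.
\]
Since $e(X)\ge w(C)-|S(C)\setminus R(X)|$, we obtain
\begin{equation}\label{eq:hall}
\sum_{Y\in I}e(Y)\le e(X)+\Big|\bigcup_{Y\in I}D_Y\Big|.
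\end{equation}

If $X$ is a join, then \eqref{eq:hall} holds for every set of children. We let $L(X,Y)$ be the sets provided by Lemma~\ref{lem:hall} and define $p(X,Y)$ by (i). Then (ii) and (iii) hold.

Suppose that $X$ is not a join. We first show that $D_Y\cap D_{Y'}=\emptyset$ for adjacent children $Y,Y'$. Indeed, suppose that $b\in D_Y\cap D_{Y'}$, and pick $a\in R(X)$, $u\in Y$ and $v\in Y'$. Then $uv$ is an edge of $G[M_a\cap M_b]$, and $X$ is the smallest node of $\T_a$ containing both its ends. As $b\notin R(X)$, Lemma~\ref{lem:common} says that $X$ is a join, a contradiction.

Now let $L(X,Y)$ be any subset of $D_Y$ of size $\min\{e(Y),|D_Y|\}$, and define $p(X,Y)$ by (i). Then (ii) holds. In checking (iii) we may discard the children with $p(X,Y)=0$. The remaining members of $I$ have $p(X,Y)=e(Y)-|D_Y|$, and their sets $D_Y$ are pairwise disjoint, so (iii) follows from \eqref{eq:hall}.
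\end{proof}

Say that a colour $c$ is \emph{available} at a node $Y$ if $c\subseteq R(Y)$, and that it is \emph{new} at $Y$ if $Y$ is maximal under inclusion among the nodes at which $c$ is available. For each $a\in c$, the nodes at which $c$ is available all belong to $\T_a$, and by \eqref{eq:monotone} they are closed under taking descendants. In particular, the nodes at which $c$ is new are pairwise disjoint. The next claim shows that they can conflict only in a very limited way.

\begin{claim}\label{cl:conflict}
Suppose that a colour $c$ is new at two distinct nodes $Y,Y'$, and that $G$ has an edge between $Y$ and $Y'$. Then for each $a\in c$, the nodes $Y$ and $Y'$ have the same parent in $\T_a$, and this parent is a join.
\end{claim}
\begin{proof}
Write $c=\{a,b\}$, and take an edge $uv$ with $u\in Y$ and $v\in Y'$. Both ends lie in $M_a\cap M_b$. Let $X$ be the smallest node of $\T_a$ containing $u$ and $v$. It properly contains $Y$ and $Y'$, so $c$ is not available at $X$, which means that $b\notin R(X)$. By Lemma~\ref{lem:common}, $X$ is a join and $c$ is available at its children containing $u$ and $v$. These children contain $Y$ and $Y'$ respectively, so by maximality they equal $Y$ and $Y'$.
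\end{proof}

Let $Y$ be a node which is not a root. We say that $Y$ \emph{requests} the ordered pair $(a,b)$ if $a\in R(X)$ and $b\in L(X,Y)$ for some parent $X$ of $Y$. In this case $\{a,b\}$ is available at $Y$ but not at $X$, its parent in $\T_a$, and so $\{a,b\}$ is new at $Y$. By \eqref{eq:partition}, the number of ordered pairs requested by $Y$ is
\[
d(Y)=\sum_{X\text{ a parent of }Y}|R(X)|\cdot|L(X,Y)|.
\]
We can grant half of the requests of each node without creating any conflict.

\begin{claim}\label{cl:new}
For each non-root node $Y$ we can choose a set $B(Y)$ of $\floor{d(Y)/2}$ colours which are new at $Y$, so that $B(Y)\cap B(Y')=\emptyset$ whenever $Y,Y'$ are disjoint non-root nodes with an edge between them.
\end{claim}
\begin{proof}
For a colour $c=\{a,b\}$ with $a\ne b$, form an auxiliary graph on the nodes at which $c$ is new, joining two of them if $G$ has an edge between them. A \emph{token} is a pair $(c,\Gamma)$, where $\Gamma$ is a component of this auxiliary graph. If $Y$ requests $(a,b)$, we charge the request to the token $(\{a,b\},\Gamma)$ with $Y\in\Gamma$.

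At most one member of $\Gamma$ requests $(a,b)$. Indeed, if $|\Gamma|\ge2$, then by Claim~\ref{cl:conflict} all members of $\Gamma$ have the same parent $X$ in $\T_a$, and $X$ is a join. A member $Y$ requests $(a,b)$ only if $b\in L(X,Y)$, and these sets are pairwise disjoint by Claim~\ref{cl:reserve}(ii). In the same way at most one member of $\Gamma$ requests $(b,a)$. So each token is charged at most twice.

Let $E_Y$ be the set of tokens charged by requests of $Y$. For every set $I$ of non-root nodes we get
\[
\sum_{Y\in I}\floor{d(Y)/2}\le\frac12\sum_{Y\in I}d(Y)\le\Big|\bigcup_{Y\in I}E_Y\Big|.
\]
By Lemma~\ref{lem:hall} with $e=0$, we can give each $Y$ exactly $\floor{d(Y)/2}$ tokens from $E_Y$, using no token twice. Let $B(Y)$ be the set of their colours. These colours are distinct, because $Y$ lies in at most one component for each colour. Finally, suppose that $c\in B(Y)\cap B(Y')$ for disjoint nodes $Y,Y'$ with an edge between them. Then $Y$ and $Y'$ lie in the same component $\Gamma$ for $c$, so the token $(c,\Gamma)$ was used twice, a contradiction.
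\end{proof}

We are now in a position to distribute the colours.

\begin{claim}\label{cl:palettes}
There are sets of colours $P(Y)$ for all nodes $Y$, and $P(X,Y)\subseteq P(X)$ for all nodes $X$ and children $Y$ of $X$, such that
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item every colour in $P(Y)$ is available at $Y$, and $|P(Y)|\ge f(e(Y))$;
\item $P(X,Y)\cap P(X,Y')=\emptyset$ whenever $Y,Y'$ are adjacent children of $X$;
\item if $Y$ is not a root, then $P(Y)=B(Y)\cup\bigcup_XP(X,Y)$, where $X$ ranges over the parents of $Y$.
\end{enumerate}
\end{claim}
\begin{proof}
We process the nodes in order of decreasing size, so that every node comes after all its parents.

First we explain how to define the sets $P(X,Y)$ once $P(X)$ has been defined and satisfies (i), where $|X|\ge2$. Pick one vertex from each child $Y$ of $X$ and give it weight $p(X,Y)$. These vertices lie in some $M_a\neq V(G)$, so they induce a $P_5$-free graph with fewer vertices than $G$. Two of them are adjacent exactly when the corresponding children are. By Claim~\ref{cl:reserve}(iii), every clique of this graph has weight at most $e(X)$. Since $|P(X)|\ge f(e(X))$, the induction hypothesis provides sets $P(X,Y)\subseteq P(X)$ which satisfy (ii) and have
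\begin{equation}\label{eq:inherited}
|P(X,Y)|\ge f(p(X,Y)).
\end{equation}

It remains to define $P(Y)$ and verify (i), assuming that all parents of $Y$ have been processed. If $Y$ is a root, let $P(Y)$ consist of all $f(|R(Y)|)$ colours available at $Y$. This is enough by \eqref{eq:excess}.

Otherwise define $P(Y)$ by (iii). All its colours are available at $Y$, by \eqref{eq:monotone} and Claim~\ref{cl:new}. Moreover, the union in (iii) is disjoint: the colours in $P(X,Y)$ are subsets of $R(X)$, the sets $R(X)$ are pairwise disjoint by \eqref{eq:partition}, and a colour in $B(Y)$ is available at no parent of $Y$. For each parent $X$ apply Lemma~\ref{lem:numeric} with $r=|R(X)|$, $t=|L(X,Y)|$ and $p=p(X,Y)$. Here $t+p=e(Y)$, and $r+t\le|R(Y)|$ because $R(X)$ and $L(X,Y)$ are disjoint subsets of $R(Y)$. Summing over the parents and using \eqref{eq:partition}, we get
\[
\frac{d(Y)}2+\sum_Xf(p(X,Y))=\sum_X\left(\frac{|R(X)|\,|L(X,Y)|}{2}+f(p(X,Y))\right)\ge\sum_X\frac{|R(X)|}{|R(Y)|}\,f(e(Y))=f(e(Y)).
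\]
As $f$ takes integer values, the inequality remains true when $d(Y)/2$ is rounded down. Together with \eqref{eq:inherited} this gives $|P(Y)|\ge f(e(Y))$.
\end{proof}

Assign the set $P(\{v\})$ to each vertex $v$. It contains at least $f(e(\{v\}))=f(w(v))$ colours, so the following claim is all that remains.

\begin{claim}\label{cl:proper}
If $uv$ is an edge of $G$, then $P(\{u\})\cap P(\{v\})=\emptyset$.
\end{claim}
\begin{proof}
Suppose that a colour $c$ lies in both sets, and fix $a\in c$. We will trace $c$ upwards in $\T_a$, using the following fact:
\begin{equation}\label{eq:trace}
\text{if $c\in P(Y)$ and $c$ is available at a parent $X$ of $Y$, then $c\in P(X,Y)\subseteq P(X)$.}
\end{equation}
To see this, note first that $Y$ is not a root. Indeed, if $Y=M_b$, then $q_b\in Y\subsetneq X\subseteq M_a$. This forces $q_b=q_a$, as $Q$ is a clique, and so $Y=M_a$, a contradiction. Hence Claim~\ref{cl:palettes}(iii) applies to $Y$. The colour $c$ is not new at $Y$, and by \eqref{eq:partition} it is available at no parent other than $X$. So it lies in $P(X,Y)$, proving \eqref{eq:trace}.

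Let $Y_u\ni u$ and $Y_v\ni v$ be nodes at which $c$ is new. By repeated use of \eqref{eq:trace}, we have $c\in P(Z)$ for every node $Z$ on the path from $\{u\}$ to $Y_u$ in $\T_a$, and for every node $Z$ on the path from $\{v\}$ to $Y_v$.

Suppose that $Y_u=Y_v$. Let $X\subseteq Y_u$ be the smallest node of $\T_a$ containing $u$ and $v$, and let $Y\ni u$ and $Y'\ni v$ be children of $X$. These children are adjacent, and $c$ is available at $X$. So \eqref{eq:trace} gives $c\in P(X,Y)\cap P(X,Y')$, contrary to Claim~\ref{cl:palettes}(ii).

Suppose that $Y_u\ne Y_v$. By Claim~\ref{cl:conflict} both nodes have a parent in $\T_a$, so, as in the proof of \eqref{eq:trace}, neither is a root. As $c$ is available at none of their parents, Claim~\ref{cl:palettes}(iii) gives $c\in B(Y_u)\cap B(Y_v)$. This contradicts Claim~\ref{cl:new}.
\end{proof}

This completes the induction and the proof of Theorem~\ref{thm:weighted}.
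\end{proof}

Theorem~\ref{thm:chi} is the case of Theorem~\ref{thm:weighted} in which all weights equal $1$ and $k=\omega(G)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be a $P_5$-free graph on $n\ge1$ vertices, and let $h=\hom(G)$. By Theorem~\ref{thm:chi},
\begin{equation}\label{eq:final}
n\le\alpha(G)\chi(G)\le\alpha(G)\binom{\omega(G)+1}{2}\le\frac{h^2(h+1)}{2}\le h^3.
\end{equation}

For the second assertion we use Kim's theorem \cite{Kim}: there is a constant $c>0$ such that, for every integer $h\ge2$, some triangle-free graph with at least $ch^2/\log h$ vertices has independence number at most $h$. Let $F$ be the complement of such a graph. Then $\omega(F)\le h$ and $\alpha(F)\le2$, and $F$ is $P_5$-free since $\alpha(P_5)=3$. As $P_5$ is connected, the disjoint union of $\floor{h/2}$ copies of $F$ is also $P_5$-free. It has no clique or independent set of size more than $h$, and it has at least $ch^3/(3\log h)$ vertices. This number is at least $n$ for some $h=O((n\log n)^{1/3})$, and any induced subgraph on $n$ vertices is then as required.
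\end{proof}

\section{Concluding remarks}

We have shown that the smallest value of $\hom(G)$ over $P_5$-free graphs on $n$ vertices is $n^{1/3+o(1)}$. The off-diagonal bound $n\le\alpha\binom{\omega+1}{2}$ in \eqref{eq:final} is also nearly sharp throughout its range. Taking $\floor{\alpha/2}$ copies of the graph $F$ above, with $h=\omega$, shows that it is tight up to a factor of $O(\log\omega)$ for all $\alpha,\omega\ge2$. We have not been able to close this logarithmic gap.

\begin{prob}
Does every $P_5$-free graph $G$ on $n$ vertices satisfy $\hom(G)=\Omega((n\log n)^{1/3})$?
\end{prob}

A bound of the form $\chi=O(\omega^2/\log\omega)$ would give a positive answer. Note, however, that any improvement of Theorem~\ref{thm:chi} would also improve Wagon's bound for $2K_2$-free graphs.

Theorem~\ref{thm:chi} yields explicit exponents for an infinite family of forests, through an argument from \cite{Wagon}. Let $H_j$ be the disjoint union of $P_5$ and $j$ edges, and let $Q$ be a maximum clique of an $H_j$-free graph, where $j\ge1$. For distinct $q,q'\in Q$ the set $M(q)\cap M(q')$ induces an $H_{j-1}$-free graph. Each remaining vertex lies in $M(q)$ for exactly one $q\in Q$, and by the maximality of $Q$ those with the same $q$ form an independent set. By induction on $j$, all $H_j$-free graphs have $\chi=O(\omega^{2j+2})$, and hence $\hom=\Omega(n^{1/(2j+3)})$. We do not claim that these exponents are optimal.

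Our argument does not extend directly to longer paths, for which Lemma~\ref{lem:P5} fails. The chromatic number has recently been bounded by a polynomial in $\omega$ for $P_7$-free graphs \cite{P7}, and by a quasi-polynomial for every forbidden path \cite{Quasi}. Now that Conjecture~\ref{conj:EH} is known for all paths, it is natural to ask for their exponents as well.

\begin{prob}
Determine the optimal Erd\H{o}s--Hajnal exponent of $P_t$ for $t\ge6$. Is it of order $1/t$?
\end{prob}

\end{document}
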